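\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\hg}{\hat g}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\gd}{\bar\partial}
\newcommand{\Lb}{\underline L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title[Stability of supersymmetric compactifications for $n\geq3$]{Supersymmetric compactifications are globally stable in every spatial dimension $n\geq 3$}
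\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a closed Ricci-flat manifold whose universal cover carries a nonzero parallel spinor. We prove that the product of $(1+n)$-dimensional Minkowski space with $K$ is nonlinearly stable under the vacuum Einstein equations for every $n\geq3$. This settles a conjecture of Andersson, Blue, Wyatt and Yau, who treated $n\geq9$. The initial data need not be Schwarzschild near infinity.
\end{abstract}

\maketitle

\section{Introduction}

Let $(K,k)$ be a closed connected Ricci-flat manifold of dimension $d$ whose universal cover carries a nonzero parallel spinor. Examples are flat tori, Calabi--Yau manifolds, and manifolds with holonomy $G_2$ or $\mathrm{Spin}(7)$. If $\eta$ is the Minkowski metric, then
\[
\hg=\eta+k
\]
is a vacuum metric on $\R^{1+n}\times K$. As in \cite{ABWY}, we call it a spacetime with a supersymmetric compactification.

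Penrose \cite{Penrose} argued that such spacetimes are classically unstable. Andersson, Blue, Wyatt and Yau \cite{ABWY} proved that they are stable when $n\geq9$, for data that are exactly Schwarzschild outside a compact set. They conjectured stability for all $n\geq3$, and singled out the physical case $n=3$ as their Conjecture 1.2. We prove both statements.

Write $r=|x|$ for $x\in\R^n$, $\jb r=(1+r^2)^{1/2}$, and $e$ for the Euclidean metric. Tensors are measured with $dt^2+e+k$.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and let $(K,k)$ be as above. There are constants $N_0$ and $C$ such that the following holds for every sufficiently small $\delta_0>0$ and every $\eps_0$ that is sufficiently small depending on $\delta_0$. Let $(\R^n\times K,\gamma,\kappa)$ be a smooth solution of the vacuum constraint equations of the form
\[
\gamma=\gamma_\flat+\exp(f_0)\,k+\gamma',\qquad \kappa=\kappa_\flat+f_1k+\kappa',
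\]
where $\gamma_\flat,\kappa_\flat$ are symmetric tensors on $\R^n$, $f_0,f_1$ are functions on $\R^n$, and $\gamma',\kappa'$ are arbitrary symmetric tensors on $\R^n\times K$. Assume that for $0\leq j\leq N_0$
\begin{equation}\label{eq:geomdata}
\begin{aligned}
|\p^j(\gamma_\flat-e,f_0)|+\jb r|\p^j(\kappa_\flat,f_1)|&\leq\eps_0\jb r^{-\frac{n-1}2-j+\delta_0},\\
|\nabla[e+k]^j(\gamma',\kappa')|&\leq\eps_0\jb r^{-N_0}.
\end{aligned}
\end{equation}
Then the maximal globally hyperbolic development is causally geodesically complete. It can be written as $(\R^{1+n}\times K,g)$, with
\[
|g-\hg|\lesssim\begin{cases}\eps_0(1+|t|+r)^{-1+C\delta_0},&n=3,\\[2pt] \eps_0(1+|t|+r)^{-\frac{n-1}2+\frac5{16}},&n\geq4.\end{cases}
\]
For $n=3$, the massive part $u$ of $g$, defined in \eqref{eq:split}, satisfies $|u|\lesssim\eps_0(1+|t|+r)^{-3/2}$.
\end{theorem}

The hypothesis covers the smooth data considered in \cite{ABWY}. It also covers Kerr ends, and the time-symmetric data obtained by conformally rescaling a small compactly supported perturbation of $e+k$. For $n\geq9$, the decay rate in \cite[Theorem 1.1]{ABWY} is $t^{-(n-2)/4}$.

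Two limitations should be noted. The part of the data that is not a warped product must decay at a high polynomial rate; theorem \ref{thm:reduced} replaces this by a weaker but less explicit condition. Also, we use integrability of the infinitesimal Ricci-flat deformations of $k$. This is automatic for the manifolds above, whereas the argument of \cite{ABWY} needs only linear stability of $k$.

The perturbation consists of finitely many massless fields $p$ and an infinite tower $u$ of Klein--Gordon fields. When $n=3$, the field $p$ decays no faster than $t^{-1}$. If $K$ is curved, the equations in a fixed wave gauge contain terms $p\cdot p$ and $p\cdot u$ without derivatives, and these are too large to be treated as errors. We therefore expand $g$ about an exact family of vacuum metrics $G(p)$, and impose a wave gauge relative to the member of this family selected by $g$ itself. Every term in the equations then contains $u$ or a derivative of $p$. Moreover, $p$ acts on $u$ through self-adjoint and skew-adjoint operators on $K$. This gives an almost conserved quantity along timelike rays, and hence the sharp rate $t^{-3/2}$ for $u$.

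The price is a source $p\cdot\p p$ in the equation for $u$. At top order it is harmless, because it does not enter the equation for the components of $g$ tangent to $K$.

\subsection*{Background and Previous Work.}
The closest earlier result for $n=3$ is the theorem of Huneau, Stingo and Wyatt \cite{HSW} for $K=\Sp^1$. Their decay assumptions have a different form from \eqref{eq:geomdata}, and we do not claim to recover all of their data. Before that, Wyatt \cite{Wyatt} treated perturbations of toroidal compactifications that are independent of the torus. We know of no earlier result for curved $K$ and $n\leq8$. Chen and Wang \cite{ChenWang} study a semilinear model on the product of the Milne spacetime with $K$.

Many of our tools come from these papers and from work on the stability of Minkowski space. The splitting into massless and massive parts is used in \cite{HSW}, and the tensorial energy in \cite{ABWY}. The null structure, and the transport estimates near the light cone, follow Lindblad and Rodnianski \cite{LR}. Integration of Klein--Gordon equations along rays goes back to Klainerman \cite{Klainerman}. LeFloch and Ma \cite{LM} combined it with Kirchhoff's formula for the Einstein--Klein--Gordon system. Counting a Lorentz field as several derivatives is a device of Ionescu and Pausader \cite{IP}. We also use Alinhac's ghost weight \cite{Alinhac}. Reference metrics that move in an Einstein moduli space appear in \cite{Sesum,AM}.

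\subsection*{Outline of Paper.}
Section \ref{sec:prelim} introduces the gauge and derives the structure of the equations. Sections \ref{sec:linear} and \ref{sec:energy} contain the linear estimates. Section \ref{sec:proof} proves stability, first for $n=3$ and then for $n\geq4$.

\section{Preliminaries}\label{sec:prelim}

The indices $\mu,\nu$ refer to $\R^{1+n}$, the indices $A,B,C$ to $K$, and other Greek indices to both. A \emph{fibre} is a set $\{(t,x)\}\times K$.

\subsection{The Lichnerowicz Laplacian and the moduli}
Let $\cL=-\Delta_k-2R\circ$, where $(R\circ u)_{AB}=R_{ACBD}u^{CD}$. The following theorem is all that we use about parallel spinors.

\begin{theorem}[{\cite[Theorem 1.1]{DWW}, \cite[Corollary 4 and its proof]{AKWW}}]\label{thm:moduli}
The operator $\cL$ is nonnegative on symmetric $2$-tensors. There is a smooth family $k(\phi)$ of Ricci-flat metrics, defined for $\phi=(\phi^0,\dots,\phi^m)$ near $0$, such that $k(0)=k$ and the tensors $\p_jk(0)$ form a basis of $\ker\cL$.
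\end{theorem}

The second assertion builds on \cite{Nordstrom}. Its proof takes fixed points of the deck group on a finite cover, so $K$ itself need not be oriented or spin. It is trivial if $d\leq2$. We arrange that $k(\phi)=\exp(\phi^0)\,k(0,\phi^1,\dots,\phi^m)$.

Let $\nabla^\phi$ and $R^\phi$ be the connection and curvature of $\eta+k(\phi)$, for constant $\phi$. On each fibre, $\cL_\phi=-\Delta_{k(\phi)}-2R^\phi\circ$ acts separately on the three blocks $u_{\mu\nu}$, $u_{\mu A}$, $u_{AB}$ of a symmetric tensor. Let $\Pi_\phi$ be the $L^2(k(\phi))$-orthogonal projection onto its kernel. Let $\vartheta^i(\phi)$ be the harmonic, hence parallel, $1$-forms of $k(\phi)$ that represent a fixed basis of $H^1(K;\R)$. We identify them with vector fields.

\begin{lemma}\label{lem:kernel}
For small $\phi$, the projection $\Pi_\phi$ is smooth in $\phi$, and $M_\phi=\cL_\phi+\Pi_\phi$ is bounded below by a positive constant. The tensors $\p_jk(0)$ have constant trace and zero divergence, and $\nabla^0_{\vartheta^i(0)}\p_jk(0)=0$.
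\end{lemma}

\begin{proof}
If $v\in\ker\cL$, then $\tr v$ and $\Div v$ are harmonic, hence parallel. Thus $\|\Div v\|^2=-\jb{v,\nabla\Div v}=0$.

On the first two blocks, $\cL_\phi$ is nonnegative and its kernel has constant dimension. For the third block, compute with $k(\phi)$ and put $\beta_j=\Div\p_jk-\frac12\nabla\tr\p_jk$. This form is $O(\phi)$ and is orthogonal to the parallel forms. We can therefore solve $\Delta X_j=\beta_j$ with $X_j=O(\phi)$. The tensors $\p_jk-\Lie_{X_j}k$ solve the linearised Ricci-flat equation in the harmonic gauge. They are thus $m+1$ independent elements of $\ker\cL_\phi$. By continuity of the eigenvalues, they span the kernel and all other eigenvalues stay positive.

Finally, differentiating $\Lie_{\vartheta^i(\phi)}k(\phi)=0$ at $\phi=0$ shows that $\Lie_{\vartheta^i}\p_jk(0)$ has the form $\Lie_Xk$. It also lies in $\ker\cL$, so it is divergence free. Hence it is orthogonal to itself.
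\end{proof}

For $p=(h_{\mu\nu},a_{\mu i},\phi)$, define
\[
G(p)=\eta+k(\phi)+h_{\mu\nu}\,dx^\mu dx^\nu+2a_{\mu i}\,dx^\mu\,\vartheta^i(\phi).
\]
For constant $p$ this metric is $\nabla^\phi$-parallel, and hence Ricci flat. The derivative $G'(0)$ is an isomorphism onto $\ker\cL_0$. By the implicit function theorem on each fibre, every metric near $\hg$ has a unique decomposition
\begin{equation}\label{eq:split}
g=G(p)+u,\qquad p=p(t,x),\qquad\Pi_\phi u=0 .
\end{equation}
The decomposition is Lorentz covariant, and $\phi$ depends only on the block $g_{AB}$.

\subsection{Vector fields and the foliation}
The data are placed at $t=1$. Put
\[
\tau=t+r,\qquad q=r-t,\qquad c=\tfrac1{100},\qquad w=d+4 .
\]

\begin{definition}[Words]
A \emph{word} $\Gamma$ is a composition of translations $\p_\mu$, Lie derivatives along the Lorentz fields $Z_{\mu\nu}=x_\mu\p_\nu-x_\nu\p_\mu$, and fibre derivatives $\nabla=\nabla^0_A$. In the \emph{order} $|\Gamma|$, each Lorentz letter counts $w$ and each other letter counts $1$. The number of Lorentz letters is $\ell(\Gamma)$. A \emph{base word} contains no $\nabla$. A \emph{bare word} contains only Lorentz letters, and may be empty. We write $D=(\p,\nabla)$.
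\end{definition}

Since $[\p,Z]$ is a translation, translations can be moved to the left in a word without increasing $|\Gamma|$ or $\ell(\Gamma)$.

Let $L=\p_t+\p_r$, $\Lb=\p_t-\p_r$ and $\xi=d(t-r)$. Let $\gd$ denote $L$ or a unit angular derivative. For $r\sim t$,
\begin{equation}\label{eq:frame}
\begin{gathered}
\p_\mu f=\tfrac12\xi_\mu\Lb f+O(|\gd f|),\qquad \p_\mu\p_\nu f=\tfrac14\xi_\mu\xi_\nu\Lb^2f+O(|\gd\p f|),\\
|\gd f|\lesssim t^{-1}(|Zf|+|q||\p f|).
\end{gathered}
\end{equation}
In particular $|\Box f|\lesssim|\gd\p f|$, where $\Box=\eta^{\mu\nu}\p_\mu\p_\nu$. Modulo $O(\tau^{-1})Z$, every translation is a bounded multiple of $\p_t$ when $r\leq2t$, and of $\p_r$ when $r\geq t$. This gives
\begin{equation}\label{eq:box}
\Box f=O(\tau^{-1}|\p Z^{\leq1}f|)+\begin{cases}-(1-r^2/t^2)\,\p_t^2f,&r\leq2t,\\ (1-t^2/r^2)\,\p_r^2f,&r\geq t,\end{cases}
\end{equation}
and consequently
\begin{equation}\label{eq:second}
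|q||\p^2f|\lesssim\tau|\Box f|+|\p Z^{\leq1}f| .
\end{equation}

We foliate $\{t\geq1\}$ by graphs $\Sigma_\sigma=\{t=\sigma F_\sigma(r/\sigma)\}$, $\sigma\geq1$. The smooth profiles $F_\sigma$ are chosen so that:
\begin{itemize}
\item $F_1=1$, $\frac45\leq F_\sigma\leq1$, $0\leq F_\sigma'\leq\frac35$, and $\p t/\p\sigma\sim1$;
\item $F_\sigma(z)=1$ for $z\geq\frac34$;
\item for large $\sigma$, $F_\sigma$ is independent of $\sigma$ and equals $(z^2+\frac{16}{25})^{1/2}$ for $z\leq\frac12$.
\end{itemize}
Such a family is obtained by interpolating slowly in $\log\sigma$ between $1$ and the final profile. The leaves are uniformly spacelike, and $t\sim\sigma$ on them. For large $\sigma$ they are hyperboloids where $r\leq\sigma/2$. We write $\|\cdot\|$ for the norm of $L^2(\Sigma_\sigma\times K,dx\,d\mu_k)$.

The \emph{wave zone} is
\[
\cW=\{t\geq t_*,\ |q|\leq t^c\},
\]
where $t_*$ is a large constant. It lies in the flat part of the leaves. Outside $\cW$ we have $\jb q\gtrsim\tau^c$.

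\subsection{The reduced Einstein equations}

\begin{definition}[Adapted wave gauge]
Let $V^\gamma=g^{\alpha\beta}(\nabla[g]-\nabla^\phi)^\gamma_{\alpha\beta}$, where on each fibre $\phi$ has the value given by \eqref{eq:split}. The gauge condition is $V=0$. The reduced equations are $2\,\mathrm{Ric}[g]=\Lie_Vg$.
\end{definition}

In $\nabla^\phi_\alpha\nabla^\phi_\beta$ we freeze $\phi$, so that $\nabla^\phi_\mu\nabla^\phi_A=\nabla^\phi_A\p_\mu$. Set
\[
\cP=g^{\alpha\beta}\nabla^\phi_\alpha\nabla^\phi_\beta+2R^\phi\circ,\qquad Y=\nabla^\phi g=dx^\mu\otimes\p_\mu G(p)+\nabla^\phi u .
\]
The operator $\cP$ preserves the three blocks. We claim that the reduced equations read
\begin{equation}\label{eq:E}
\cP u+g^{\mu\nu}\p_\mu\p_\nu G(p)+2g^{\mu A}\nabla^\phi_A\p_\mu G(p)=Q+X+O(u^2).
\end{equation}
Here $O(u^2)$ contains no derivatives, and
\begin{align*}
Q_{\alpha\beta}&=g^{\gamma\delta}g^{\rho\lambda}\big(Y_{\beta\delta\lambda}Y_{\rho\alpha\gamma}+Y_{\alpha\gamma\rho}Y_{\lambda\beta\delta}-\tfrac12Y_{\beta\delta\lambda}Y_{\alpha\gamma\rho}+Y_{\gamma\alpha\rho}Y_{\delta\beta\lambda}-Y_{\gamma\alpha\rho}Y_{\lambda\beta\delta}\big),\\
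X_{\alpha\beta}&=\big(g_{\beta C}\,\p_\alpha\phi^j+g_{\alpha C}\,\p_\beta\phi^j\big)\,g^{AB}\,\p_{\phi^j}(\nabla^\phi)^C_{AB}.
\end{align*}
Note that $X_{AB}=0$, since $\phi$ is constant on fibres.

To see \eqref{eq:E}, use the standard formula for a fixed reference metric \cite[Section 2.4]{ABWY}. It consists of $g^{\alpha\beta}\nabla^\phi_\alpha\nabla^\phi_\beta g$, the term $Q$, and the curvature term
\[
-g^{\gamma\delta}\big(g_{\alpha\lambda}(R^\phi)^\lambda{}_{\gamma\beta\delta}+g_{\beta\lambda}(R^\phi)^\lambda{}_{\gamma\alpha\delta}\big).
\]
The tensor $R^\phi$ is Ricci flat and annihilates parallel vectors. Hence the curvature term vanishes at $G(p)$ and equals $2R^\phi\circ u+O(u^2)$ at $G(p)+u$. The term $X$ arises when the derivative in $\Lie_Vg$ falls on $\phi$.

Equation \eqref{eq:E} is a quasilinear wave equation for $g$. Its lower-order coefficients involve $\phi$ and $\p\phi$, which are smooth functionals of $g$ and $\p g$ in $L^2$ of the fibre. The usual energy proof of local well-posedness \cite{CB} therefore applies on sets $U\times K$, with finite speed of propagation in $x$. If the constraints and $V=0$ hold initially, the Bianchi identity gives $V\equiv0$ as usual. From now on we assume $V\equiv0$.

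\begin{definition}[Monomials]
A \emph{factor} of order $|\Gamma|$ is an expression $\Gamma u$ or $\Gamma p$. We call $\Gamma u$ \emph{massive}. We call $\Gamma p$ \emph{differentiated} if $\Gamma$ contains a translation, and \emph{bare} if $\Gamma$ is bare.

A \emph{monomial} is a multilinear expression in factors, formed from contractions with smooth tensors on $K$ and integrations over $K$. If there are at least three factors, the coefficients may depend smoothly on $(p,u)$, and the monomial is called \emph{cubic}. The \emph{total order} is the sum of the orders of the factors. A monomial is \emph{admissible} if it has at least two factors, not all of them bare.
\end{definition}

Applying a word $\Gamma$ to an admissible monomial gives a sum of admissible monomials, and raises the total order by at most $|\Gamma|$. We write $\cN$ for a sum of quadratic monomials with one massive factor and no bare factor. We write $\cC$ for a sum of admissible cubic monomials. In both cases the total order is at most $2$.

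Let $Q_0$ be the symmetric bilinear form obtained from $Q$ by setting $g=\hg$. For a base word $\Gamma$, put
\[
Y^p_\Gamma=dx^\mu\otimes G'(0)\p_\mu\Gamma p,\qquad Y_\Gamma=Y^p_\Gamma+D\Gamma u,\qquad(\cB Y)_\gamma=\hg^{\alpha\beta}\big(Y_{\alpha\beta\gamma}-\tfrac12Y_{\gamma\alpha\beta}\big).
\]

\begin{lemma}[Structure of the equations]\label{lem:structure}
With $B^\mu=-a^\mu_i\nabla^\phi_{\vartheta^i(\phi)}$, we have
\begin{align}
(\eta-h)^{\mu\nu}\p_\mu\p_\nu p&=\cQ(\p p,\p p)+\cN+\cC,\label{eq:p}\\
(\eta-h)^{\mu\nu}\p_\mu\p_\nu u+2B^\mu\p_\mu u-M_\phi u&=O(p\cdot\p p)+O(\p p\cdot\p p)+\cN+\cC,\label{eq:u}
\end{align}
where the $O$-terms are quadratic monomials in the factors shown, and
\[
\cQ(\p p,\p p)=G'(0)^{-1}\Pi_0\big[Q_0(Y^p_\emptyset,Y^p_\emptyset)-\eta^{\mu\nu}G''(0)(\p_\mu p,\p_\nu p)\big].
\]
The operators $B^\mu$ are skew-adjoint in $L^2(k(\phi))$ and commute with $M_\phi$. Moreover, $\Pi_0\Gamma u$ and $\cB Y_\Gamma$ are sums of admissible monomials, of total order at most $|\Gamma|$ and $|\Gamma|+1$ respectively.
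\end{lemma}

\begin{proof}
The claims about $B^\mu$ hold because parallel fields are Killing. Every term of \eqref{eq:E} contains $u$ or a derivative of $p$. Up to $O(p^2)+O(u)$, the blocks of $g^{-1}$ are $(\eta-h)^{\mu\nu}$, $-a^\mu_i\vartheta^{iA}$ and $k(\phi)^{AB}$. Since $\Pi_\phi u=0$, it follows that $\cP u$ equals the left side of \eqref{eq:u} modulo $\cN+\cC$. By lemma \ref{lem:kernel}, the third term of \eqref{eq:E} is of type $\cN+\cC$.

Now apply $\Pi_\phi$ to \eqref{eq:E}. It commutes with $M_\phi$ and $B^\mu$. Differentiating $\Pi_\phi u=0$ shows that $\Pi_\phi\p u$ and $\Pi_\phi\p^2u$ are of type $\cN+\cC$. Modulo $\cN+\cC$, the only nonzero block of $X$ is $X_{\mu A}=\p_\mu\phi^j(\beta_j)_A$, with $\beta_j=O(\phi)$ as in the proof of lemma \ref{lem:kernel}. This block is annihilated by $\Pi_\phi$. Inverting $\Pi_\phi G'(p)$ gives \eqref{eq:p}. Substituting \eqref{eq:p} into \eqref{eq:E} gives \eqref{eq:u}.

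For the last assertion, apply $\Gamma$ to $\Pi_0u=(\Pi_0-\Pi_\phi)u$ and to the gauge condition $g^{\alpha\beta}(Y_{\alpha\beta\gamma}-\frac12Y_{\gamma\alpha\beta})=0$.
\end{proof}

The system \eqref{eq:p}--\eqref{eq:u} loses a derivative, because $\cN$ contains $u\cdot D^2u$. The next lemma avoids this loss.

\begin{lemma}[The commuted equation]\label{lem:commuted}
Let $\Gamma$ be a base word containing a translation, and put
\[
\Phi_\Gamma=\Gamma u+G'(p)\Gamma p .
\]
Then $\cP\Phi_\Gamma=F_\Gamma$ is a sum of admissible monomials. Each has total order at most $|\Gamma|+2$, at most $\ell(\Gamma)$ Lorentz letters, and no factor of order greater than $|\Gamma|+1$. The quadratic ones have the following properties.
\begin{enumerate}
\item A bare factor that multiplies a massive factor has at least one Lorentz letter.
\item Suppose that one factor has order $|\Gamma|+1\geq3$ and contains no $\nabla$, and that the other is not massive. Then, with $|\Gamma'|=|\Gamma|-1$, the term is one of
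\begin{align*}
T_1&:\ Q_0(Y^p_\emptyset,Y_\Gamma);\\
T_2&:\ (\p h)^{\mu\nu}\p_\mu\p_\nu\Gamma'u\quad\text{or}\quad G'(0)(\p h)^{\mu\nu}\p_\mu\p_\nu\Gamma'p;\\
T_3&:\ O(p\cdot\p\Gamma\phi),\text{ with vanishing $AB$ block};\\
T_4&:\ \eta^{\mu\nu}G''(0)(\p_\mu p,\p_\nu\Gamma p)\quad\text{or}\quad G''(0)(\p p,\Box\Gamma'p).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
By the product rule,
\[
\cP(G'(p)\Gamma p)=g^{\mu\nu}G'(p)\p_\mu\p_\nu\Gamma p+2g^{\mu A}\nabla^\phi_AG'(p)\p_\mu\Gamma p+2g^{\mu\nu}G''(p)(\p_\mu p,\p_\nu\Gamma p)+\dots
\]
The omitted terms contain $\Gamma p$ and at least one further factor, because $\cL_0G'(0)=0$.

Apply $\Gamma$ to \eqref{eq:E}. By Lorentz covariance, every letter falls on a factor. When all letters fall on the most differentiated factor on the left side, we obtain $\cP\Gamma u$ and the first two terms above. These are absorbed in $\cP\Phi_\Gamma$. They include all factors of order $|\Gamma|+2$, and all quadratic terms in which $p$ itself multiplies a massive factor.

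A remaining factor of order $|\Gamma|+1$ can arise in two ways. Either all letters fall on one first derivative in $Q$, $X$ or $G''(\p p,\p p)$, or exactly one translation falls on the coefficient of a second derivative. This gives the list.
\end{proof}

\subsection{Null structure}
For a $3$-tensor $Y$ symmetric in its last two indices, put
\[
U=\tfrac12Y(\Lb,\cdot,\cdot),\qquad[Y]=|Y-\xi\otimes U|+|\cB Y| .
\]
Let $U_\perp$ be the restriction of $U$ to the orthogonal complement of $L$ and $\Lb$.

\begin{lemma}\label{lem:null}
We have $|U(L,L)|\lesssim[Y]$ and
\[
Q_0(Y,Y')=-\tfrac12\jb{U_\perp,U'_\perp}\,\xi\otimes\xi+O\big([Y]|Y'|+|Y|[Y']\big).
\]
\end{lemma}

\begin{proof}
By linear algebra and polarisation, it suffices to consider $Y=Y'=\xi\otimes U$ with $\cB Y=0$. This condition says that $-U(L,\cdot)=\frac12(\tr U)\xi$. Thus $U(L,\cdot)$ vanishes on $L^\perp$, $\tr U=-U(L,\Lb)$, and $\hg(U,U)=\frac12U(L,\Lb)^2+|U_\perp|^2$. The five terms of $Q_0$ are $\xi\otimes\xi$ times, respectively,
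\[
\tfrac14(\tr U)^2,\qquad\tfrac14(\tr U)^2,\qquad-\tfrac12\hg(U,U),\qquad0,\qquad-\tfrac14(\tr U)^2 .
\]
Their sum is $-\frac12|U_\perp|^2$.
\end{proof}

Let $\pi$ be the Euclidean orthogonal projection, on the space of values of $p$, whose kernel is spanned by $(h,a,\phi)=(\xi\otimes\xi,0,0)$. It depends only on $x/r$. For $Y=Y^p_\Gamma$ we have $|U_\perp|\lesssim|\pi\Lb\Gamma p|$.

\section{Sobolev and wave estimates}\label{sec:linear}

\begin{lemma}[Sobolev estimates]\label{lem:sobolev}
Let $\Gamma$ range over the words of order at most $nw+d$. On $\Sigma_\sigma\times K$,
\[
|f|\lesssim\sigma^{-n/2}\sum_\Gamma\|\Gamma f\|_{L^2(r\leq\sigma)}\qquad\text{if }r\leq\sigma/2 .
\]
If $r\geq\sigma/2$, $0<\rho\leq2r$ and $S=\{r\leq|x|\leq r+\rho\}$, then
\begin{align*}
\sup_{\Sp^{n-1}\times K}|f(r,\cdot)|&\lesssim\sum_\Gamma\|\Gamma f(r,\cdot)\|_{L^2(\Sp^{n-1}\times K)},\\
r^{n-1}\|f(r,\cdot)\|^2_{L^2(\Sp^{n-1}\times K)}&\lesssim\|f\|_{L^2(S)}\big(\|\p f\|_{L^2(S)}+\rho^{-1}\|f\|_{L^2(S)}\big).
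\end{align*}
\end{lemma}

\begin{proof}
For large $\sigma$ and $r\leq\sigma/2$, the boosts are tangent to $\Sigma_\sigma$. Up to sign, they equal $t\p_{x^i}$ in the coordinates $x$ on the leaf. The first bound follows by rescaling the ball. For bounded $\sigma$ it is the usual Sobolev inequality. The other two are the Sobolev inequality on $\Sp^{n-1}\times K$ and the one-dimensional trace inequality.
\end{proof}

\begin{lemma}[The flat wave equation]\label{lem:wave}
Let $\Box\psi=F+\p_\mu f^\mu$ for $1\leq\sigma\leq\sigma_*$. Suppose that
\[
\jb r^{-1}|\psi|+|\p\psi|+|f^0|\leq\kappa_0\jb r^{-\frac{n+1}2+\delta_0}\qquad\text{at }t=1 .
\]
Then $\psi=\psi_0+\psi_1+\psi_2$, where $\|\psi_2\|\lesssim\int_1^\sigma\|f\|\,d\sigma'$ and the following hold.
\begin{enumerate}
\item If $n=3$, then $|\psi_0|\lesssim\kappa_0\tau^{-1+\delta_0}$ and
\begin{equation}\label{eq:kirchhoff}
r\|\psi_1(t,r\,\cdot)\|_{L^2(\Sp^2)}\lesssim\iint_{|r-r'|\leq t-t'}\|F(t',r'\,\cdot)\|_{L^2(\Sp^2)}\,r'\,dr'\,dt' .
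\end{equation}
If $0<b<\frac12$ and $\int_{t+r=v}r\sup_{\Sp^2}|F|\,dr\leq v^{-1+b}$ for all $v$, then $|\psi_1|\lesssim b^{-1}\tau^{-1+b}$.
\item If $n\geq4$, then $\|\psi_0\|_{L^2(r\leq\rho)}\lesssim\kappa_0(\sigma+\rho)^{1/2+\delta_0}$. If $\|rF\|\leq\sigma^{-1/2}$ for all $\sigma$, then $\|\psi_1\|\lesssim\sigma^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Solve $\Box\chi^\mu=f^\mu$ and $\Box\psi_1=F$ with zero data, and put $\psi_2=\p_\mu\chi^\mu$. The bound for $\psi_2$ is the energy inequality. The remainder $\psi_0$ is a free wave with data $(\psi,\p_t\psi+f^0)$.

For $n=3$, Kirchhoff's formula can be written as
\[
\psi_1(t,r\omega)=-\frac1{2r}\int_1^t\int_{|r-(t-t')|}^{r+t-t'}\big(\mathsf AF(t',r'\,\cdot)\big)(\omega)\,r'\,dr'\,dt' .
\]
Here $\mathsf A$ averages over a circle on $\Sp^2$ centred at $\omega$, whose radius depends only on $(t-t',r,r')$. It is a contraction on $L^2(\Sp^2)$ and on $L^\infty(\Sp^2)$. This gives \eqref{eq:kirchhoff}. On the domain of integration, $|t-r|\leq t'+r'\leq t+r$. The pointwise bound therefore follows from
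\[
r^{-1}\int_{|t-r|}^{t+r}\jb v^{-1+b}\,dv\lesssim b^{-1}\tau^{-1+b}.
\]
The same computation bounds the spherical means of the data, and hence $\psi_0$.

For $n\geq4$, use the dual Hardy inequality $\|\p_x\Delta^{-1}v\|_{L^2}\lesssim\|rv\|_{L^2}$. Extend $F$ by zero and write $F=\p_i(\p_i\Delta^{-1}F)$ at each fixed $t$. By Cauchy--Schwarz, the $L^1_tL^2_x$ norm of $\p_x\Delta^{-1}F$ on $\{t\sim T\}$ is $O(T^{1/2})$. The argument used for $\psi_2$ now bounds $\psi_1$. For $\psi_0$, finite speed of propagation lets us cut off the data at $r\sim2(\sigma+\rho)$. Then $\psi_0=\p_t\chi$ for a free wave $\chi$ with data $(\Delta^{-1}\p_t\psi_0,\psi_0)$, and we apply the energy inequality to $\chi$.
\end{proof}

\section{Energy integrals and inequalities}\label{sec:energy}

For a symmetric tensor $\Phi$, put $|\Phi|_1=|\Phi|+|D\Phi|$, and let $\|\Phi\|_1$ be the corresponding $L^2$ norm. Define
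\begin{align*}
E[\Phi]&=\|\p\Phi\|^2+\int_{\Sigma_\sigma\times K}\jb{\cL_0\Phi,\Phi},\qquad\qquad\mathsf m(\sigma)=\sup_{\Sigma_\sigma\times K}(|p|+|u|),\\
\cE&=|\p_th^{\mu\nu}\jb{\p_\mu\Phi,\p_\nu\Phi}|+\big(|\p_\mu h^{\mu\nu}|+|\p a|+|\p\phi|+|p||\p p|+|u|_1\big)|\Phi|_1^2 .
\end{align*}

\begin{lemma}\label{lem:energy}
Let $\cP\Phi=F$, and let $\mathsf m$ be small. Then
\begin{equation}\label{eq:energy}
E[\Phi](\sigma)\lesssim\|\Phi\|_1^2(1)+\mathsf m\|\Phi\|_1^2(\sigma)+\int_1^\sigma\big(\|F\|\|\Phi\|_1+\|\cE\|_{L^1}\big)\,d\sigma' ,
\end{equation}
and
\begin{equation}\label{eq:ghost}
\int_{(\cW\cap\{T/2\leq t\leq T\})\times K}\big(|\gd\Phi|^2+\jb{\cL_0\Phi,\Phi}\big)\lesssim T^c\sup_{T/2\leq\sigma\leq T}\big((1+T\mathsf m)\|\Phi\|_1^2+T\|F\|\|\Phi\|_1+T\|\cE\|_{L^1}\big).
\end{equation}
Both estimates hold for each block of $\Phi$ separately. They also hold for $(\eta-h)^{\mu\nu}\p_\mu\p_\nu\Phi=F$ on $\R^{1+n}$, with $\cL_0$ omitted and $|\Phi|_1=|\p\Phi|$.
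\end{lemma}

\begin{proof}
Use the inner product and fibre volume of $dt^2+e+k(\phi)$ to form the current
\[
J^\mu=\int_K\Big(g^{\mu\beta}\jb{\nabla^\phi_\beta\Phi,\p_t\Phi}-\tfrac12\delta^\mu_0\big(g^{\alpha\beta}\jb{\nabla^\phi_\alpha\Phi,\nabla^\phi_\beta\Phi}-2\jb{R^\phi\circ\Phi,\Phi}\big)\Big).
\]
Integration by parts on $K$ gives $\p_\mu J^\mu=\int_K(\jb{F,\p_t\Phi}+O(\cE))$. Indeed, derivatives of the inner product, the volume, $\nabla^\phi$ and $R^\phi$ are $O(\p\phi)$, and $\nabla^\phi_Ag^{\alpha\beta}=O(\nabla^\phi u)$. The leaves are uniformly spacelike and $\cL_0\geq0$. Hence the flux through $\Sigma_\sigma$ is comparable to $E[\Phi]$, up to $O(\mathsf m\|\Phi\|_1^2)$. This proves \eqref{eq:energy}.

For \eqref{eq:ghost}, multiply $J$ by $\chi(q/T^c)$. Here $\chi$ is bounded, $\chi'\geq0$ is supported in $[-2,2]$, and $\chi'=1$ on $[-1,1]$. The additional bulk term is
\[
\tfrac12T^{-c}\chi'\int_K\big(|\gd\Phi|^2+\jb{\cL_0\Phi,\Phi}+O(\mathsf m|\Phi|_1^2)\big).
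\]
Integrating between $\Sigma_{T/2}$ and $\Sigma_T$ gives the claim.
\end{proof}

\section{Proof of stability}\label{sec:proof}

\subsection{Stability for the reduced Einstein equations}
Choose an integer $l$ that is large depending on $n$ and $d$, and put
\[
N_1=lw-1,\qquad N=(2l-1)w-1 .
\]
A bare word of order at most $N$ then has order at most $N+1-w\leq N-4$. In a monomial, we call one factor of largest order \emph{high} and the others \emph{low}. If the total order is at most $N+1$, the low factors have order at most $N_1$.

\begin{theorem}\label{thm:reduced}
Let $n\geq3$, let $\delta_0>0$ be sufficiently small, and let $\eps_0$ be sufficiently small depending on $\delta_0$. Take smooth data for \eqref{eq:E} at $t=1$ that satisfy the constraints and $V=0$. Suppose that at $t=1$, for $|\Gamma|\leq N$ and $i=0,1,2$,
\begin{equation}\label{eq:data}
|\Gamma u|\leq\eps_0\jb r^{-\frac{n+1}2},\qquad|\p^i\Gamma p|\leq\eps_0\jb r^{-\frac{n-1}2-i+\delta_0},
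\end{equation}
where time derivatives are computed from the equation. Then the solution exists for all $t\geq1$. It satisfies \eqref{B1}--\eqref{B6} below if $n=3$, and \eqref{H1}--\eqref{H2} if $n\geq4$, with $\eps=O(\eps_0)$.
\end{theorem}

We use a continuity argument on the region $1\leq\sigma\leq\sigma_*$. Put
\[
\eps=C_0\eps_0,\qquad\eps_1=\eps_0+\eps^{3/2}.
\]
We assume the bounds with constant $\eps$, and prove them with constant $O(\eps_1)$. Implicit constants may depend on $K,n,N,\delta_0$, but not on $C_0$ or $\sigma_*$. The bounds are thus strictly improved if $C_0$ is large and $\eps_0$ is small.

On bounded intervals of $\sigma$, local energy estimates propagate the decay in $r$ given by \eqref{eq:data}, in $L^2$ of unit balls. That decay is strictly stronger than the bootstrap bounds require. The bootstrap quantities are therefore finite and continuous in $\sigma_*$, and the improvement implies the theorem.

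Until section \ref{sec:high}, let $n=3$. Set
\[
\delta_1=4N\delta_0,\qquad\delta=N\delta_1,\qquad b_\ell=(2N+4+\ell)\delta .
\]
The symbol $\theta$ denotes a multiple of $\delta$ by a constant depending only on $N$, and may change from line to line. We take $\delta_0$ so small that every $\theta$ below is less than $c/1000$.

Write $\ell=\ell(\Gamma)$. The $L^2$ bootstrap assumptions are
\begin{align}
\|\p\Gamma p\|&\leq\eps\sigma^{(|\Gamma|+2)\delta},&&|\Gamma|\leq N-2,\tag{B1}\label{B1}\\
\|\Gamma u\|&\leq\eps\sigma^{b_\ell},&&|\Gamma|\leq N-1,\tag{B2a}\label{B2a}\\
\|\Gamma p\|_{L^2(\rho\leq r\leq\rho+1)}&\leq\eps(\sigma+\rho)^{b_\ell},&&\Gamma\text{ bare},\ |\Gamma|\leq N,\ \rho\geq0,\tag{B2b}\label{B2b}\\
\|\p\Gamma\phi\|+\|D\Gamma u_{AB}\|&\leq\eps\sigma^{b_N},&&\Gamma\text{ base},\ |\Gamma|=N-1,\tag{B3a}\label{B3a}\\
\|\p\Gamma p\|+\|D\Gamma u\|&\leq\eps\sigma^{b_N+\delta},&&|\Gamma|=N-1.\tag{B3b}\label{B3b}
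\end{align}
The pointwise assumptions, for $|\Gamma|\leq N_1$, are
\begin{align}
|\Gamma p|&\leq\eps\tau^{-1+\max(\ell,1)\delta_1},\qquad|\Gamma u|\leq\eps\tau^{-3/2+\ell\delta_1},\tag{B4}\label{B4}\\
|\p^i\Gamma p|&\leq\eps\tau^{-1+\delta_1/2}\jb q^{-5i/8}\qquad(i=1,2),\tag{B5}\label{B5}\\
|\pi\Lb p|&\leq\eps t^{-1}\qquad\text{in }\cW.\tag{B6}\label{B6}
\end{align}
The absence of a loss in \eqref{B6}, and in the bound for $u$ when $\ell=0$, is essential.

\subsection{Preliminary decay estimates}

\begin{lemma}\label{lem:weak}
For $|\Gamma|\leq N_1+4w$,
\begin{align}
|\Gamma p|+|\Gamma u|&\lesssim\eps\tau^{-1+\theta},\label{W1}\\
|\p^i\Gamma p|&\lesssim\eps\tau^{-1+\theta}\jb q^{-3i/4}\qquad(i=1,2),\label{W2}\\
|\Gamma u|&\lesssim\eps\tau^{-2+\theta}\qquad\text{where }t-r\leq t^{1-c}.\label{W3}
\end{align}
For base words with $|\Gamma|\leq N_1+2w$, we have in $\cW$
\begin{equation}\label{W4}
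|\gd\Gamma p|+[Y^p_\Gamma]+|(\p\Gamma h)(L,L)|\lesssim\eps t^{-2+c+\theta}.
\end{equation}
If \eqref{B1}--\eqref{B3b} hold with constant $O(\eps_1)$, then so do these bounds.
\end{lemma}

\begin{proof}
Each step below loses a number of orders that depends only on $d$. This is affordable because $l$ is large. Estimate \eqref{W1} follows from lemma \ref{lem:sobolev} with $\rho=1$, since \eqref{B2b} gives $\|\Gamma p\|_{L^2(r\leq\sigma)}\lesssim\eps\sigma^{1/2+\theta}$ for bare $\Gamma$.

By \eqref{eq:p} and \eqref{W1}, $|\Box\Gamma p|\lesssim\eps^2\tau^{-2+\theta}$. Thus \eqref{eq:second} gives $|\p^2\Gamma p|\lesssim\eps\tau^{-1+\theta}\jb q^{-1}$. On a segment of length $\rho$ we have
\[
|f'|\lesssim\rho^{-1}\sup|f|+\rho\sup|f''| .
\]
Taking $\rho\sim\jb q^{1/2}$ gives $|\p\Gamma p|\lesssim\eps\tau^{-1+\theta}\jb q^{-1/2}$. To stay in the bootstrap region, we use spatial segments on which $r$ increases and, for $r\leq2t$, past-directed segments parallel to $\p_t$. For $r\geq2t$ we use $|\p_tf|\lesssim r^{-1}|Zf|+|\p_xf|$ instead.

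Each quadratic term in $\Box\Gamma p$ has a differentiated factor or two massive factors. In the latter case \eqref{B4} applies to the low one. Hence $|\Box\Gamma p|\lesssim\eps^2\tau^{-2+\theta}\jb q^{-1/2}$. Repeating the argument with $\rho\sim\jb q^{3/4}$ proves \eqref{W2}.

For \eqref{W3}, let $\Gamma$ be a base word and $v=\Gamma u$. By \eqref{eq:u} and \eqref{W1}, $(\Box-M_0)v=O(\eps^2\tau^{-2+\theta})$ in $H^j(K)$. If $0\leq t-r\leq t^{1-c}$, then \eqref{eq:box} gives
\[
\|v\|_{H^j(K)}\lesssim t^{-c}\|\p^2v\|_{H^j(K)}+\eps\tau^{-2+\theta}.
\]
Iterate this $1/c$ times and use \eqref{W1}.

If $r\geq t$, fix $t$ and $x/r$, and put $f(r)=\jb{M_0^jv,v}_{L^2(K)}$. By \eqref{eq:box} there is $\mu_0>0$ such that
\[
(1-t^2/r^2)f''\geq\mu_0f-C\eps^2\tau^{-4+\theta}.
\]
Compare $f$ with $C'\eps^2(R+r)^{-4+\theta}+\epsilon'r$, where $R$ and $C'$ are large constants and $\epsilon'>0$. As $f$ is bounded, a positive supremum of the difference would be attained. The inequality excludes this at an interior point. It also excludes it at $r=t$, where the leading coefficient vanishes. Letting $\epsilon'\to0$ proves \eqref{W3}.

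Finally, \eqref{W4} follows from \eqref{eq:frame}, \eqref{W1}, \eqref{W3}, the statement about $\cB Y_\Gamma$ in lemma \ref{lem:structure}, and lemma \ref{lem:null}. The nonlinear terms above are $O(\eps^2)$, which proves the last assertion.
\end{proof}

\subsection{$L^2$ estimates}
We now improve \eqref{B1}--\eqref{B3b}. All monomials in this subsection have total order at most $N+1$ and factors of order at most $N$. Besides $\|\cdot\|$, we use the norm
\[
\|F\|_*=\int_0^\infty\|F\|_{L^2(\Sp^2\times K)}\,r\,dr
\]
on $\Sigma_\sigma$, which controls the right side of \eqref{eq:kirchhoff}. A term is \emph{negligible} in one of these norms if the integral of its norm over $T/2\leq\sigma\leq T$ is $O(\eps^2T^{-c/20})$ for all $T$. Such a term is integrable in $\sigma$, even after multiplication by $\sigma^\theta$.

\subsubsection*{Step 1: products.}
Let $m(r)$ be a product of powers of $\tau$ and $\jb q$. For any $f$,
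\begin{equation}\label{eq:prod1}
\|mf\|\leq\sup m\,\|f\|,\qquad\|mf\|_*\leq\|m\|_{L^2(dr)}\|f\| .
\end{equation}
For a bare factor $f$ with $\ell$ letters, \eqref{B2b} gives
\begin{equation}\label{eq:prod2}
\|mf\|\lesssim\eps\|\tau^{b_\ell}m\|_{L^2(dr)},\qquad\|mf\|_*\lesssim\eps\|\tau^{b_\ell}m\|_{L^1(dr)} .
\end{equation}
We apply these to the high factor, with $m$ the bound for the low factors from \eqref{B4} and \eqref{B5}. If the high factor is bare, then some low factor is not, and that factor is $O(\eps\tau^{-1+\delta}\jb q^{-1/2})$. We obtain:
\begin{enumerate}
\item[(a)] Every admissible monomial has norm $\|\cdot\|\lesssim\eps^2\sigma^{-1+\theta}$.
\item[(b)] Admissible cubic monomials are negligible in both norms.
\item[(c)] A low massive factor times a high factor that is not bare is negligible in $\|\cdot\|$.
\item[(d)] Outside $\cW$, a quadratic term with a differentiated low factor is negligible in $\|\cdot\|$. It is also negligible there in $\|\cdot\|_*$ if the high factor is not bare, or if the low factor contains two translations.
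\end{enumerate}

Let $\Gamma$ be a base word with a translation and $|\Gamma|\leq N-1$. By (a), $\Phi_\Gamma$ differs from $\Gamma u+G'(0)\Gamma p$ by $O(\eps^2\sigma^{-1+\theta})$ in $\|\cdot\|_1$, and $\Pi_0\Gamma u$ is of the same size. Hence, block by block,
\begin{equation}\label{eq:coercive}
\|\p\Gamma p\|+\|\Gamma u\|_1\lesssim E[\Phi_\Gamma]^{1/2}+\eps^2\sigma^{-1+\theta}.
\end{equation}
For any base word with $|\Gamma|+i+2\leq N$, equation \eqref{eq:u} and elliptic regularity for $M_0$ give
\begin{equation}\label{eq:elliptic}
\|\nabla^{\leq i+2}\Gamma u\|\lesssim\|\nabla^{\leq i}\Box\Gamma u\|+\eps^2\sigma^{-1+\theta}.
\end{equation}
These estimates are fibrewise, so they can be restricted to $\cW$.

\subsubsection*{Step 2: the wave zone.}
Let $\Gamma$ be a base word with $|\Gamma|\leq N-1$. Call the following quantities \emph{good}:
\begin{itemize}
\item $\gd\Gamma p$;
\item $\gd\Gamma u$ and $[Y_\Gamma]$, if $\Gamma$ contains a translation;
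\item $\nabla^i\Gamma u$, if $i\leq2$ and $i+|\Gamma|\leq N$;
\item $[Y^p_\Gamma]$, if $|\Gamma|\leq N-2$.
\end{itemize}
Let $\cG(t)$ be the sum of their $L^2$ norms over $(\cW\cap\Sigma_t)\times K$. We claim that
\begin{equation}\label{eq:good}
\int_{T/2}^T\cG^2\,dt\lesssim\eps^2T^{c+\theta}.
\end{equation}

Apply \eqref{eq:ghost} to $\Phi_\Gamma$ when $\Gamma$ has a translation, and to $\Gamma p$ when $\Gamma$ is bare. By (a), the right side is $O(\eps^2T^{c+\theta})$. As in \eqref{eq:coercive}, this controls $\gd\Gamma p$ and, for words with a translation, $\gd\Gamma u$ and $\nabla^{\leq1}\Gamma u$. If $|\Gamma|\leq N-2$, then \eqref{eq:elliptic} and $|\Box\Gamma u|\lesssim|\gd\p\Gamma u|$ control $\nabla^{\leq2}\Gamma u$. The bounds for $[Y_\Gamma]$ and $[Y^p_\Gamma]$ follow from lemma \ref{lem:structure} and (a). This proves \eqref{eq:good}.

From \eqref{eq:good} and Step 1 we obtain:
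\begin{enumerate}
\item[(e)] In $\cW$, a low factor times a good quantity is negligible in both norms. So is a quantity of size $O(\eps t^{-2+c+\theta})$ times any factor.
\end{enumerate}
By \eqref{B6} and \eqref{W4}, in $\cW$ the derivative $\p_\mu p$ is $O(\eps/t)$ apart from a multiple of $\xi_\mu\,\xi\otimes\xi$ in $\p_\mu h$. That multiple is $O(\eps t^{-1+\delta})$, and it contributes to $\cE$ only through $|L\Phi|^2$. Outside $\cW$, \eqref{B5} gives $|\p p|\lesssim\eps/\tau$. Thus, for $\Phi=\Phi_\Gamma$, for its blocks, and for $\Phi=\Gamma p$,
\begin{equation}\label{eq:error}
\|\cE\|_{L^1}\lesssim\eps\sigma^{-1}\|\Phi\|_1^2+\eps\sigma^{-1+\delta}\cG^2+\eps^3\sigma^{-2+\theta}.
\end{equation}
The last two terms have total integral $O(\eps^3)$.

\subsubsection*{Step 3: bare factors.}
Let $\Gamma$ be bare, with $\ell$ letters. By \eqref{eq:p},
\[
\Box\Gamma p=\sum(\Gamma_1h)^{\mu\nu}\p_\mu\p_\nu\Gamma_2p+\Gamma(\cQ+\cN+\cC),
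\]
where the sum runs over the splittings of $\Gamma$. When $\p^2\Gamma_2p$ is high, write the term as $\p_\mu((\Gamma_1h)^{\mu\nu}\p_\nu\Gamma_2p)$ minus a product of differentiated factors. This gives
\[
\Box\Gamma p=F+\p_\mu f^\mu,\qquad\|f\|\lesssim\eps^2\sigma^{-1+(N+1)\delta}.
\]
The source $F$ consists of cubic terms, quadratic terms without bare factors, and terms
\[
S=(\Gamma_1h)^{\mu\nu}\p_\mu\p_\nu\Gamma_2p\qquad\text{with $\Gamma_1h$ bare and high.}
\]
Decompose $\Gamma p=\psi_0+\psi_1+\psi_2$ by lemma \ref{lem:wave}. Then $|\psi_0|\lesssim\eps_1\tau^{-1+\delta_0}$ and $\|\psi_2\|\lesssim\eps^2\sigma^{(N+1)\delta}$.

First consider the interval $I_t=\{t^c/2\leq q\leq t^c\}$ in $\cW\cap\Sigma_t$. There \eqref{eq:kirchhoff} involves $F$ only on $\{q\geq t^c/2\}$. By \eqref{B5}, \eqref{W3}, \eqref{eq:prod1} and \eqref{eq:prod2}, this part of $F$ has norm $\|\cdot\|_*\lesssim\eps^2\sigma'^{-1+\theta}t^{-c/8+\theta}$ on $\Sigma_{\sigma'}$. Using Cauchy--Schwarz for $\psi_2$, we find
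\begin{equation}\label{eq:ext}
t^{-c}\int_{I_t}r\|\Gamma p\|_{L^2(\Sp^2)}\,dr\lesssim\eps_1t^{\delta_0}+\eps^2t^{-c/8+\theta}\lesssim\eps_1t^{\delta_0}.
\end{equation}

By lemma \ref{lem:null}, $\p_r((\Gamma h)(L,L))$ is bounded by good quantities. Integrating in $r$ from $I_t$ gives, in $\cW$,
\begin{equation}\label{eq:LL2}
t\|(\Gamma h)(L,L)\|_{L^2(\Sp^2)}\lesssim\eps t^{\delta_0}+t^{c/2}\cG .
\end{equation}
If $|\Gamma|\leq N_1+1$, we can instead use \eqref{W4}, together with \eqref{eq:ext} and the Sobolev inequality on $\Sp^2$. This gives, in $\cW$,
\begin{equation}\label{eq:LLinf}
|(\Gamma h)(L,L)|\lesssim\eps t^{-1+\delta_0}.
\end{equation}

By \eqref{eq:frame}, \eqref{W4} and (e), in $\cW$ the term $S$ equals $\frac14(\Gamma_1h)(L,L)\Lb^2\Gamma_2p$ plus a negligible term. The weight $\jb q^{-5/4}$ in \eqref{B5} belongs to $L^1\cap L^2$. So \eqref{eq:LL2} and (d) give
\begin{equation}\label{eq:S}
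\|S\|+\|S\|_*\lesssim\eps^2\sigma^{-1+2\delta}+\text{negligible}.
\end{equation}
This bound holds for every base word $\Gamma_2$ such that $\p^2\Gamma_2p$ is low.

The other quadratic terms of $F$ are of three kinds.
\begin{itemize}
\item If the high factor is differentiated, then $\|\cdot\|_*\lesssim\eps^2\sigma^{-1+(N+1)\delta}$.
\item If the high factor is massive and the low factor is differentiated, the term is negligible by (d) and (e).
\item If both are massive, with $\ell_1$ Lorentz letters on the low factor and $\ell_2$ on the high one, then
\[
\|\cdot\|_*\lesssim\eps^2\sigma^{-1+\ell_1\delta_1+b_{\ell_2}}\leq\eps^2\sigma^{-1+b_\ell}.
\]
\end{itemize}
Now \eqref{eq:kirchhoff} proves \eqref{B2b} with constant $O(\eps_1)$.

A better bound holds in $\cW$. For a point of $\cW\cap\Sigma_t$, estimate \eqref{eq:kirchhoff} involves only points with $t'-r'\leq t^c$. When $t'\geq t^{2c}$, \eqref{W3} applies at these points, and the terms of the third kind are negligible there. The times $t'\leq t^{2c}$ contribute $O(\eps^2t^{2cb_\ell})$. Since $(N+1)\delta\leq b_\ell/2$, we get
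\begin{equation}\label{eq:barezone}
\|\Gamma p\|_{L^2(\cW\cap\{\rho\leq r\leq\rho+1\})}\lesssim\eps_1\sigma^{b_\ell/2}.
\end{equation}

\subsubsection*{Step 4: the energy of $p$.}
Let $\Gamma$ be a base word of order $j\leq N-2$. Then
\begin{equation}\label{eq:Gp}
(\eta-h)^{\mu\nu}\p_\mu\p_\nu\Gamma p=\sum_{\Gamma_1\neq\emptyset}(\Gamma_1h)^{\mu\nu}\p_\mu\p_\nu\Gamma_2p+\sum\cQ(\p\Gamma_1p,\p\Gamma_2p)+\Gamma(\cN+\cC).
\end{equation}
We show that the right side has norm $O(\eps^2\sigma^{-1+(j+2)\delta})$, up to negligible terms.

The terms $\Gamma(\cN+\cC)$ are negligible by (b)--(e). Here we use that a massive factor multiplying a differentiated one has order at most $N-1$, and so is good.

Any quadratic term whose high factor is $\p\Gamma'p$ with $|\Gamma'|\leq j-1$ obeys the claimed bound, by \eqref{B1} and \eqref{B4}. The terms $S$ are covered by \eqref{eq:S}. Two terms remain.
\begin{itemize}
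\item The term $(\p h)^{\mu\nu}\p_\mu\p_\nu\Gamma_2p$ with $|\Gamma_2|=j-1$ is negligible, by \eqref{eq:frame}, \eqref{W4}, (d) and (e).
\item The term $\cQ(\p p,\p\Gamma p)$ is $O(\eps t^{-1}|\p\Gamma p|)$ plus a negligible term, by lemma \ref{lem:null}, \eqref{B6}, (d) and (e).
\end{itemize}
Estimates \eqref{eq:energy} and \eqref{eq:error} now give $\|\p\Gamma p\|^2\lesssim\eps_0^2+\eps^3\sigma^{2(j+2)\delta}$. This improves \eqref{B1}.

\subsubsection*{Step 5: the energy of $\Phi_\Gamma$.}
Let $\Gamma$ be a base word with a translation, $|\Gamma|\leq N-1$ and $\ell=\ell(\Gamma)$. We go through the quadratic terms of $F_\Gamma$ that are not already negligible by (c)--(e).
\begin{itemize}
\item Suppose that one factor is bare and the other massive, with $\ell_1$ Lorentz letters on the low factor and $\ell_2$ on the high one. By lemma \ref{lem:commuted}(1), the bare factor has a Lorentz letter, so the massive one has order at most $N-1$. Then \eqref{B4}, \eqref{B2a} and \eqref{eq:prod2} bound the norm by $\eps^2\sigma^{-1+\ell_1\delta_1+b_{\ell_2}}\leq\eps^2\sigma^{-1+b_\ell}$.
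\item If the low factor is differentiated and the high one is bare, then \eqref{B5} and \eqref{eq:barezone} give $\eps^2\sigma^{-1+\delta+b_\ell/2}\leq\eps^2\sigma^{-1+b_\ell}$ in $\cW$.
\item If the high factor is differentiated and has order at most $N-1$, then \eqref{B1} gives $\eps^2\sigma^{-1+(N+1)\delta}$.
\item The only other terms are $T_1,\dots,T_4$ with $|\Gamma|=N-1$.
\end{itemize}
For $|\Gamma|\leq N-2$, estimates \eqref{eq:energy}, \eqref{eq:error} and \eqref{eq:coercive} therefore give $\|\Gamma u\|_1\lesssim\eps_1\sigma^{b_\ell}$. Estimate \eqref{eq:elliptic} trades two fibre derivatives for two translations. It also bounds $\nabla^{\leq2}\Gamma u$ by $\p^2\Gamma u$ when $\Gamma$ is bare. By induction on the number of fibre derivatives, \eqref{B2a} is improved.

Now let $|\Gamma|=N-1$. The terms $T_2$ and $T_4$ are negligible by \eqref{eq:frame}, \eqref{W4}, (d) and (e). By lemma \ref{lem:null} and \eqref{B6}, $T_1$ is a negligible term plus $O(\eps t^{-1}|Y_\Gamma|)\,\xi\otimes\xi$. Neither $\xi\otimes\xi$ nor $T_3$ has an $AB$ block. So
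\[
\|(F_\Gamma)_{AB}\|\lesssim\eps^2\sigma^{-1+b_N}+\text{negligible},
\]
and the energy estimate for this block improves \eqref{B3a}.

For the other blocks, \eqref{B3a} and \eqref{B3b} give
\[
\|T_1\|+\|T_3\|\lesssim\eps^2\sigma^{-1+b_N+\delta}+\text{negligible}.
\]
The energy estimate and \eqref{eq:elliptic} then improve \eqref{B3b}.

\subsection{Pointwise estimates}
Lemma \ref{lem:weak} now holds with $\eps_1$ in place of $\eps$. We use it to improve \eqref{B4}--\eqref{B6}.

\subsubsection*{Step 6: derivatives of $p$.}
Outside $\cW$, \eqref{W2} improves \eqref{B5}, because $\jb q\gtrsim\tau^c$. In $\cW$, put $y_\Gamma=r\Lb\Gamma p$ for base words with $|\Gamma|\leq N_1+1$, and put
\[
\tilde L=L+\tfrac14h(L,L)\Lb .
\]
Multiply \eqref{eq:Gp} by $r$, and use $r\Box f=-L\Lb(rf)+r^{-1}\Delta_{\Sp^2}f$. By \eqref{eq:frame} and lemmas \ref{lem:null} and \ref{lem:weak},
\begin{equation}\label{eq:transport}
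\begin{aligned}
\tilde Ly_\Gamma={}&-\tfrac14\sum_{\Gamma_1\neq\emptyset\text{ bare}}(\Gamma_1h)(L,L)\,\Lb^\mu y_{\p_\mu\Gamma_2}\\
&+\sum O\big(t^{-1}|\pi y_{\Gamma_1}||\pi y_{\Gamma_2}|\big)\,(\xi\otimes\xi,0,0)+O(\eps_1t^{-2+c+\theta}).
\end{aligned}
\end{equation}
In the first sum, $\p_\mu\Gamma_2$ has smaller order and fewer Lorentz letters than $\Gamma$. The projection $\pi$ commutes with $\tilde L$ and annihilates the second sum.

Follow an integral curve of $\tilde L$ backwards until it first meets $\p\cW$, at time $t_0$. Put $\rho=t_0^c$. Let $\nu=5/8$ if $\Gamma$ is bare, and $\nu=5/4$ otherwise. By \eqref{W2}, $|y_\Gamma|\lesssim\eps_1\rho^{-\nu}$ at time $t_0$. The integral of the last term of \eqref{eq:transport} obeys the same bound. Using \eqref{eq:LLinf} and induction on $\ell=\ell(\Gamma)$, we obtain first the left and then the right estimate in
\[
|\pi y_\Gamma|\lesssim\eps_1t^{\ell\delta_0}\rho^{-\nu},\qquad|y_\Gamma|\lesssim\eps_1t^{(\ell+1)\delta_0}\rho^{-\nu}.
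\]
For $\ell=0$ the first sum in \eqref{eq:transport} is empty, so the left estimate has no loss. This improves \eqref{B6}.

Along the curve, $|dq/dt|\lesssim\eps t^{-1+\delta_0}$, so $\jb q\lesssim\rho\,t^{\delta_0}$. Since $(\ell+3)\delta_0\leq\delta_1/2$, the right estimate and \eqref{W4} improve \eqref{B5}.

\subsubsection*{Step 7: the field $p$.}
By Step 6, it suffices to consider bare $\Gamma$ with $|\Gamma|\leq N_1$. Then $|\Gamma|+2\leq N_1$, so \eqref{B4} and \eqref{B5} apply to every factor in $\Box\Gamma p$. We bound $\int_{t+r=v}r\sup_{\Sp^2}|\Box\Gamma p|\,dr$ term by term.
\begin{itemize}
\item In $\cW$, the terms $\p p\cdot\p p$ and $h\cdot\p^2p$ are $O(\eps^2t^{-2+\delta_1}\jb q^{-5/4})$, by \eqref{B5}, \eqref{eq:LLinf} and \eqref{W4}. They contribute $\eps^2v^{-1+\delta_1}$.
\item Outside $\cW$, the same terms are $O(\eps^2\tau^{-2+\theta}\jb q^{-5/4})$. They contribute $\eps^2v^{-1-c/4+\theta}$.
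\item Terms with one differentiated and one massive factor, and cubic terms, contribute $\eps^2v^{-9/8+\theta}$.
\item Terms with two massive factors are $O(\eps^2\tau^{-3+\ell\delta_1})$. They contribute $\eps^2v^{-1+\ell\delta_1}$.
\end{itemize}
Lemma \ref{lem:wave}(1), with $f=0$, now improves the first bound in \eqref{B4}.

\subsubsection*{Step 8: the field $u$.}
By \eqref{W3}, we may assume that $t-r\geq t^{1-c}$. Let $\Gamma$ be a base word, and let $i+|\Gamma|\leq N_1$. Put $j=i+d$ and $v=\Gamma u$. It suffices to prove
\begin{equation}\label{eq:goal}
\|v\|_{H^j(K)}\lesssim\eps_1t^{-3/2+\ell\delta_1}.
\end{equation}
Commuting \eqref{eq:u} with $\Gamma$ gives
\[
(\eta-h)^{\mu\nu}\p_\mu\p_\nu v+2B^\mu\p_\mu v-M_\phi v=F .
\]
The monomials in $\nabla^{\leq j}F$ have total order at most $N_1+d+2$, and are of four kinds.
\begin{itemize}
\item A nonempty bare word applied to $p$, times a massive factor. This occurs only if $\ell\geq1$. Both factors have order at most $N_1$, since $w>d+2$. The product is $O(\eps^2t^{-5/2+\ell\delta_1})$.
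\item Quadratic terms with a differentiated factor. These are $O(\eps^2t^{-11/4+c+\theta})$, by \eqref{W1} and \eqref{W2}.
\item Two massive factors. The high one has the form $D^{\leq w}\Gamma'u$ with $|\Gamma'|\leq N_1$. Interpolate on unit neighbourhoods between \eqref{B4} for $\Gamma'u$ and \eqref{W1} for $D^{\leq2w}\Gamma'u$. This bounds the high factor by $\eps t^{-5/4+\theta}$, so the product is $O(\eps^2t^{-11/4+\theta})$.
\item Cubic terms, which are $O(\eps^3t^{-3+\theta})$.
\end{itemize}

Put $s=(t^2-r^2)^{1/2}$, $\hat x^\mu=x^\mu/s$ and $\p_s=\hat x^\mu\p_\mu$. The ratio $\lambda=t/s$ satisfies $\lambda\leq t^{c/2}$. Both $\lambda$ and $\hat x$ are constant on rays from the origin. For scalars,
\[
\p_\mu=-\hat x_\mu\p_s+s^{-1}\hat x^\nu Z_{\mu\nu},\qquad\Box v=-s^{-3/2}\p_s^2(s^{3/2}v)+O(s^{-2}|Z^{\leq2}v|).
\]
We use \eqref{W1} for all terms that contain $Z$ or an extra power of $s^{-1}$. Along a ray, $z=s^{3/2}v$ then satisfies
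\begin{equation}\label{eq:ode}
\big(1+h(\hat x,\hat x)\big)z''+2\hat x_\mu B^\mu z'+M_\phi z=s^{3/2}\tilde F,
\end{equation}
where
\[
\|\tilde F\|_{H^j(K)}\lesssim\eps_1t^{-8/3}+\mathbf 1_{\ell\geq1}\,\eps^2t^{-5/2+\ell\delta_1}.
\]
The coefficient $h(\hat x,\hat x)=O(\lambda^2|h|)$ is small. With inner products in $L^2(k(\phi))$, define
\[
\mathsf e=\big(1+h(\hat x,\hat x)\big)\jb{M_\phi^jz',z'}+\jb{M_\phi^{j+1}z,z}\sim\|z'\|_{H^j}^2+\|z\|_{H^{j+1}}^2 .
\]
The operator $B^\mu$ is skew and commutes with $M_\phi$, so it does not contribute to $\mathsf e'$. Hence
\[
|\mathsf e'|\lesssim\lambda^3|\p p|\,\mathsf e+s^{3/2}\|\tilde F\|_{H^j}\,\mathsf e^{1/2}.
\]
By \eqref{W2}, $\lambda^3|\p p|$ has bounded integral along the ray.

The ray enters the region at a point where $t-r=t^{1-c}$. There \eqref{W3} gives
\[
\mathsf e^{1/2}\lesssim\eps_1\lambda s^{3/2}t^{-2+\theta}\lesssim\eps_1\lambda^{-3/2}.
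\]
Since $s^{3/2}\,ds=\lambda^{-5/2}t^{3/2}\,dt$, Gr\"onwall's inequality gives $\mathsf e^{1/2}\lesssim\eps_1\lambda^{-3/2}t^{\ell\delta_1}$. This proves \eqref{eq:goal}.

All bootstrap assumptions have been improved, so theorem \ref{thm:reduced} holds for $n=3$.

\subsection{The case $n\geq4$}\label{sec:high}
No null structure is needed here. We assume
\begin{equation}\label{H1}
\|f\|\leq\eps,\qquad\|f_0\|_{L^2(r\leq\rho)}\leq\eps(\sigma+\rho)^{5/8}\quad(\rho\geq0),
\end{equation}
for all massive or differentiated factors $f$, and all bare factors $f_0$, of order at most $N$. For low factors, lemma \ref{lem:sobolev} with $\rho=r$ gives
\begin{equation}\label{H2}
|f|\lesssim\eps\tau^{-\frac{n-1}2},\qquad|f_0|\lesssim\eps\tau^{-\frac{n-1}2+\frac5{16}}\leq\eps\tau^{-19/16}.
\end{equation}
It also gives $|f|\lesssim\eps\sigma^{-2}$ for $r\leq\sigma/2$. For $r\geq\sigma/2$, the function $\sup_{\Sp^{n-1}\times K}|f|$ has $L^2(r^{n-1}dr)$ norm $O(\eps)$. In that region, every bare factor, low or not, satisfies $\|f_0\|_{L^2(\Sp^{n-1})}\lesssim\eps\tau^{-19/16}$.

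It follows that every admissible monomial has norm $O(\eps^2\sigma^{-19/16})$. If the high factor is not bare, this is immediate from \eqref{H2}. If it is bare, pair it with a low factor $f$ and treat the two regions separately.

Also $\cE\lesssim\eps\tau^{-3/2}|\Phi|_1^2$. Apply \eqref{eq:energy} to $\Phi_\Gamma$, and to $\Gamma p$ for bare $\Gamma$. Estimates \eqref{eq:coercive} and \eqref{eq:elliptic} hold with errors $O(\eps^2)$. They improve the first bound in \eqref{H1}.

For bare $\Gamma$, put every term $(\Gamma_1h)^{\mu\nu}\p_\mu\p_\nu\Gamma_2p$ into divergence form as in Step 3. Then $\Box\Gamma p=F+\p_\mu f^\mu$ with $\|f^\mu\|\lesssim\eps^2\sigma^{-19/16}$. The quadratic terms of $F$ have no bare factor. From each cubic term, one can remove a low factor so that the rest is admissible. So \eqref{H2} gives $\|rF\|\lesssim\eps^2\sigma^{-1/2}$. Lemma \ref{lem:wave}(2) improves the second bound in \eqref{H1}. This completes the proof of theorem \ref{thm:reduced}. \qed

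\subsection{Proof of Theorem \ref{thm:main}}
Take $N_0=2N+n+3$. Place the data at $t=1$, with unit lapse and zero shift. Determine $\p_tg_{0\alpha}$ from $V=0$. This is the usual algebraic step, because $\phi$ depends only on $g_{AB}$.

To check \eqref{eq:data}, carry out the same construction with $\gamma'=\kappa'=0$, ignoring the constraints. Warped products have $u=0$, $a=0$ and $\phi=(\phi^0,0,\dots,0)$. The reduced equations preserve this form, and on it they read $g^{\mu\nu}\p_\mu\p_\nu p=O(\p p\cdot\p p)$. By induction on the number of time derivatives, the Taylor coefficients at $t=1$ satisfy
\[
|\p^jp|\lesssim\eps_0\jb r^{-\frac{n-1}2-j+\delta_0}\qquad(j\leq N+2).
\]
The Taylor coefficients of $(p,u)$ are smooth functions of finitely many derivatives of the data on the same fibre. Restoring $\gamma'$ and $\kappa'$ therefore changes them by $O(\eps_0\jb r^{-N_0})$. Each Lorentz letter costs one power of $\jb r$, so \eqref{eq:data} holds with constant $O(\eps_0)$.

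Theorem \ref{thm:reduced} and its time reverse now give a vacuum metric on $\R^{1+n}\times K$ with the stated decay. Causal curves have bounded speed with respect to $t$. Hence the level sets of $t$ are Cauchy surfaces.

It remains to prove completeness. By symmetry we consider only the future. Let $\zeta$ be an affinely parametrised causal geodesic, and put $v=\dot\zeta/\dot t$ and $\mathsf E=-g(\p_t,\dot\zeta)$. Then $|v|\lesssim1$, $\mathsf E\sim\dot t$, and the geodesic equation gives
\[
\Big|\frac d{dt}\log\mathsf E\Big|\lesssim|(\p_tg)(v,v)| .
\]
For $n\geq4$, the right side is $O(\eps t^{-3/2})$. For $n=3$, the bounds \eqref{B4}--\eqref{B6} and \eqref{W4} show that it is at most
\[
C\eps t^{-1}+C\eps t^{-1+\delta}\,\mathbf 1_{\cW}\,|\xi(v)| .
\]
Causality gives $\xi(v)=\frac d{dt}(t-r)\geq-C\eps t^{-1+\delta}$. Thus $t-r$ is monotone on $[T,2T]$ up to an error $O(T^\delta)$, and
\[
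\int_T^{2T}\mathbf 1_{\cW}\,|\xi(v)|\,dt\lesssim T^c .
\]
The second term is therefore integrable along $\zeta$. In all cases $\dot t\lesssim t^{C\eps}$. So $\zeta$ extends to all $t$, and its affine length $\int dt/\dot t$ is infinite.

A causally geodesically complete development admits no proper extension. It is therefore the maximal globally hyperbolic development. \qed

\end{document}
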